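\documentclass[10pt, a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hh}{\mathbb{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem*{thmA}{Theorem A}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}
\title{Sharp Strichartz inequality on the line for $4\leq r\leq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $4\leq r\leq 6$ and $\frac{2}{q}+\frac{1}{r}=\frac{1}{2}$. We prove that
$$
\|e^{it\Delta}f\|_{L^{q}_{t}L^{r}_{x}(\R\times\R)}\leq 2^{-1/q}\left(\frac{2}{r}\right)^{\frac{1}{2r}}\|f\|_{L^{2}(\R)},
$$
and that Gaussians are the only maximizers. This was known at the endpoints $r=4$ and $r=6$, by arguments which need even exponents. As applications we obtain a sharp uncertainty relation for R\'enyi entropies, and the sharp Wehrl inequality for squeezed coherent states for all powers at which it is finite. The proof runs the heat flow of the Wigner function with every covariance matrix at once. The resulting map $C(s)$ is monotone because of a wave inequality in the covariance, whose local condition is the uncertainty principle.
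\end{abstract}
\maketitle

\section{Introduction}\label{intro}

For $f\in L^{2}(\R)$ let $u=e^{it\Delta}f$ solve $iu_{t}+u_{xx}=0$, $u(0,\cdot)=f$, and put
$$
\|u\|_{L^{q}_{t}L^{r}_{x}}=\left(\int_{\R}\left(\int_{\R}|u(t,x)|^{r}dx\right)^{q/r}dt\right)^{1/q}.
$$
By a \emph{Gaussian} we mean a function $e^{-ax^{2}+bx+c}$ with $a,b,c\in\C$ and $\Re a>0$. The Strichartz inequality says that the ratio $\|e^{it\Delta}f\|_{L^{q}_{t}L^{r}_{x}}/\|f\|_{2}$ is bounded whenever
\begin{align}\label{adm}
\frac{2}{q}+\frac{1}{r}=\frac{1}{2},\qquad 2<r<\infty .
\end{align}
On every Gaussian this ratio equals
$$
S_{r}=2^{-1/q}(2/r)^{\frac{1}{2r}} .
$$
Maximizers exist by the work of Kunze \cite{Kunze} and Shao \cite{Shao}, and a well known problem asks for which exponents they are Gaussians. On the line the answer has been found to be positive in two cases.

\begin{thmA}[\cite{Foschi, HZ} for $r=6$, and \cite{BBCH, Carneiro} for $r=4$]
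If $(q,r)=(6,6)$ or $(8,4)$, then $\|e^{it\Delta}f\|_{L^{q}_{t}L^{r}_{x}}\leq S_{r}\|f\|_{2}$ for all $f\in L^{2}(\R)$.
\end{thmA}

The same holds for $q=r=4$ in the plane \cite{Foschi, HZ}. In these three cases $r$ is an even integer dividing $q$. The $q$-th power of the norm is then a quadratic form in a tensor power of $f$, and the proofs start from this fact. So do the later refinements, see for instance \cite{Suzuki}.

Gaussians were conjectured to be maximizers for general exponents, see \cite{HZ, Gon}. Gon\c{c}alves and Negro \cite{GN} proved local maximality for $q=r$ in all dimensions, and numerical experiments are reported in \cite{VFM}. On the other hand, Gon\c{c}alves, Negro and Oliveira e Silva \cite{GNO} recently showed that Gaussians fail to be maximizers for some admissible pairs. Thus the answer really depends on the exponent.

Here we settle the problem on the whole interval between the two cases of Theorem~A.

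\begin{theorem}\label{main}
Let $4\leq r\leq 6$, and let $q$ be given by \eqref{adm}. Then
\begin{align}\label{strich}
\|e^{it\Delta}f\|_{L^{q}_{t}L^{r}_{x}}\leq S_{r}\|f\|_{2}
\end{align}
for all $f\in L^{2}(\R)$. For $f\neq 0$ equality holds if and only if $f$ is a Gaussian.
\end{theorem}

\begin{remark}
The proof does not use Theorem~A, and it gives an explicit remainder term, see \eqref{deficit1}. It does not cover $r<4$, $r>6$, or the conjecture in higher dimensions. Remark~\ref{range} shows where the restriction on $r$ enters.
\end{remark}

Our starting point is the proof of $(P,Q)$ complex hypercontractivity by Ivanisvili and Kalantzopoulos \cite{IK}, which develops the flows of Janson \cite{Janson} and Ivanisvili--Volberg \cite{IV}. They alternate Gaussian averages with two nonlinear functions, and differentiate the resulting map. The derivatives of highest order cancel, and Jensen's inequality reduces what is left to a pointwise \emph{local condition}. No power is ever expanded, so the parity of the exponents plays no role. We carry out this scheme in phase space.

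Let $\gamma_{A}$ be the density of the centered normal law on $\R^{2}$ with covariance $A$. We normalize the Wigner function by
$$
W_{f}(x,p)=\frac{1}{4\pi}\int_{\R}f\left(x+\frac{v}{2}\right)\overline{f\left(x-\frac{v}{2}\right)}e^{-ipv/2}dv,
$$
so that $W_{g}=\gamma_{I}$ for $g(x)=(2\pi)^{-1/4}e^{-x^{2}/4}$. Let $\mathcal{P}$ be the set of products of $g$ with polynomials. It is dense in $L^{2}(\R)$. Throughout the paper $\alpha=r/2$, and for a function $\rho$ on $\R^{d}$, $d=1,2$, we write
$$
V(\rho)=(2\pi)^{d}\left(\alpha^{d/2}\int_{\R^{d}}|\rho|^{\alpha}\right)^{\frac{2}{\alpha-1}} .
$$
For a normal density with covariance $\Sigma$ this equals $1/\det\Sigma$. Finally, let $\Hh$ be the hyperbolic plane of positive definite $2\times 2$ matrices $\omega$ with $\det\omega=1$. If $\omega$ has eigenvalues $e^{-\tau}\leq e^{\tau}$, and $e_{\theta}=(\cos\theta,\sin\theta)$, $0\leq\theta<\pi$, is the eigenvector of $e^{-\tau}$, then the area element is $d\omega=2\sinh\tau\,d\tau\,d\theta$.

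\begin{theorem}\label{flow}
Let $\alpha\geq 2$, $\kappa>1$, and $2\kappa+1\geq\alpha$. For $\|f\|_{2}=1$ and $s\geq 1$ set
\begin{align}\label{Cs}
C(s)=\frac{(\kappa-1)s(s+1)^{2\kappa-2}}{\pi}\int_{\Hh}V(W_{f}*\gamma_{s\omega})^{\kappa}d\omega .
\end{align}
Then $C(s)\leq 1$, with equality if and only if $f$ is a Gaussian. If $f\in\mathcal{P}$, then $C$ is nondecreasing on $[1,\infty)$.
\end{theorem}

Theorem~\ref{main} is the limiting case $\kappa\to 1$. In Section~\ref{constr} we explain where $C(s)$ comes from. The inequalities are proved in Section~\ref{proof}, and the cases of equality in Section~\ref{equal}.

We will use the following standard facts, see \cite[Chapters 1 and 4]{Folland}.
\begin{itemize}
\item[(W1)] $W_{f}$ is real, and $f\mapsto W_{f}$ is continuous from $L^{2}$ to $L^{\infty}$. If $f\in\mathcal{P}$, then $W_{f}$ is a polynomial times $\gamma_{I}$. For Schwartz $f$ we have $\int W_{f}(x,p)dp=|f(x)|^{2}$.
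\item[(W2)] For each $M\in SL_{2}(\R)$ there is a unitary operator $U$, mapping the set of Gaussians onto itself, with $W_{Uf}=W_{f}\circ M^{-1}$. For $M(x,p)=(x+tp,p)$ one can take $U=e^{it\Delta}$.
\item[(W3)] Up to phase, the Gaussians of norm one are the functions $g_{\omega,y}$, $\omega\in\Hh$, $y\in\R^{2}$, with Wigner functions $\gamma_{\omega}(\cdot-y)$. By Moyal's identity
$$
W_{f}*\gamma_{\omega}(y)=\frac{1}{4\pi}|\langle f,g_{\omega,y}\rangle|^{2},
$$
and this function has integral $\|f\|_{2}^{2}$.
\end{itemize}
In particular, $W_{f}*\gamma_{A}$ is a bounded probability density if $\|f\|_{2}=1$ and $\det A\geq 1$.

\section{Applications}

\subsection{R\'enyi entropies of quadratures}\label{renyi}
Let $\|f\|_{2}=1$ and $u=e^{it\Delta}f$. For $|\theta|<\pi/2$ put
$$
\rho_{\theta}(x)=\frac{1}{\cos\theta}\left|u\left(\tan\theta,\frac{x}{\cos\theta}\right)\right|^{2},\qquad \rho_{\theta+\pi}(x)=\rho_{\theta}(-x).
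$$
If $f\in\mathcal{P}$, then by (W1) and (W2) the density $\rho_{\theta}$ is the image of $W_{f}$ under $y\mapsto y\cdot e_{\theta}$. It is the law of the quadrature $x\cos\theta+p\sin\theta$ in the state $f$. Since $q/r=2/(\alpha-1)$, the substitution $t=\tan\theta$ gives
\begin{align}\label{Phi}
\Phi(f):=S_{r}^{-q}\|u\|^{q}_{L^{q}_{t}L^{r}_{x}}=\frac{1}{\pi}\int_{0}^{\pi}V(\rho_{\theta})d\theta .
\end{align}
Let $h_{\alpha}(\rho)=\frac{1}{1-\alpha}\log\int\rho^{\alpha}$ be the R\'enyi entropy, and let $\gamma=g^{2}$ be the standard normal density. Then $\log V(\rho)=2h_{\alpha}(\gamma)-2h_{\alpha}(\rho)$. So Theorem~\ref{main} and Jensen's inequality give an uncertainty relation in which all quadratures carry the same order $\alpha$.

\begin{corollary}
If $2\leq\alpha\leq 3$ and $\|f\|_{2}=1$, then $\frac{1}{\pi}\int_{0}^{\pi}h_{\alpha}(\rho_{\theta})d\theta\geq h_{\alpha}(\gamma)$. Equality holds for $f=g$.
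\end{corollary}

\subsection{Hypercontractivity on the unit circle}
Let $H_{k}$ be the probabilists' Hermite polynomials, and let $T_{z}H_{k}=z^{k}H_{k}$ be the Mehler transform. The operators $gh\mapsto gT_{e^{i\theta}}h$ are the unitaries in (W2) which correspond to rotations. Hence for $f=gh$ we have $\rho_{\theta}=|T_{e^{-i\theta}}h|^{2}\gamma$, and Theorem~\ref{main} takes the Hermite form studied by Gon\c{c}alves \cite{Gon}.

\begin{corollary}
For $4\leq r\leq 6$ and every polynomial $h:\R\to\C$,
\begin{align}\label{herm}
\left(\frac{1}{\pi}\int_{0}^{\pi}\left(\int_{\R}\big|T_{e^{i\theta}}h\big(\sqrt{2/r}\,x\big)\big|^{r}\gamma(x)dx\right)^{q/r}d\theta\right)^{2/q}\leq\int_{\R}|h|^{2}\gamma\,dx .
\end{align}
\end{corollary}

For $h=1+\varepsilon H_{3}/\sqrt{6}$ the left hand side of \eqref{herm} is
$$
1+\varepsilon^{2}\left(\frac{4}{r^{2}}+\frac{3}{2}\Big(1-\frac{2}{r}\Big)^{2}\right)+o(\varepsilon^{2}),
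$$
while the right hand side is $1+\varepsilon^{2}$. So \eqref{herm} is false for $r>10$. This is an instance of the failure found in \cite{GNO}.

\subsection{Wehrl inequality for squeezed states}
Lieb \cite{Lieb} proved that for fixed $\omega$ and $r\geq 2$ the integral $\int|\langle f,g_{\omega,y}\rangle|^{r}dy$ is largest when $f$ is one of the $g_{\omega,y}$. The analogous statement for $SU(1,1)$, conjectured in \cite{LS}, is due to Kulikov \cite{Kulikov}. Taking $s=1$ and $\kappa=(\alpha-1)/2$ in Theorem~\ref{flow}, and using (W3), we obtain the version in which one integrates over all Gaussians.

\begin{corollary}
For every real $r>6$ and every $f\in L^{2}(\R)$,
$$
\frac{1}{4\pi}\int_{\Hh}\int_{\R^{2}}|\langle f,g_{\omega,y}\rangle|^{r}dy\,d\omega\leq\frac{32\pi}{r(r-6)}\|f\|_{2}^{r}.
$$
For $f\neq0$ equality holds if and only if $f$ is a Gaussian.
\end{corollary}

For $0<r\leq 6$ the integral diverges already for $f=g$.

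\section{The construction of $C(s)$}\label{constr}

This section is only motivation, and the proofs do not depend on it.

No bound of the form \eqref{herm} holds for a single $\theta$, since $L^{2}(\R)$ is not contained in $L^{r}(\R)$. A useful flow must therefore treat all directions together. The object which contains all the densities $\rho_{\theta}$ is $W_{f}$, so we apply the heat flow to it.

For $f=g\sum c_{k}H_{k}$ put $F(z)=\sum c_{k}z^{k}$, $z=(x-ip)/2$ and $\lambda=(s-1)/2$. Then
$$
W_{f}*\gamma_{sI}=\mathrm{const}\cdot e^{-\frac{|z|^{2}}{1+\lambda}}\,\E\left|F\left(\frac{z}{1+\lambda}+\zeta\right)\right|^{2},
$$
where $\zeta$ is a complex normal variable of variance $\lambda/(1+\lambda)$. Thus \eqref{Cs} has the same layers as the flow in \cite{IK}. There is an inner Gaussian average built from the polynomial $F$, then a power, a Gaussian integral, a second power, and an outer integral.

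A new difficulty is that the expected maximizers come in all shapes $\Sigma\in\Hh$, and the flow has to be constant on each of them. This suggests using all covariances $A$ as the time variable. Write
\begin{align}\label{coord}
A=\begin{pmatrix}a_{0}+a_{1}&a_{2}\\ a_{2}&a_{0}-a_{1}\end{pmatrix},\qquad \det A=a_{0}^{2}-a_{1}^{2}-a_{2}^{2}.
\end{align}
The group $SL_{2}(\R)$ acts on $(a_{0},a_{1},a_{2})$ by Lorentz transformations. The invariant operators are the wave operator $\Box=\partial_{0}^{2}-\partial_{1}^{2}-\partial_{2}^{2}$ and the Euler field $A\cdot\nabla=\sum a_{j}\partial_{j}$. If $W_{f}=\gamma_{\Sigma}$, then $V(W_{f}*\gamma_{A})=1/\det(A+\Sigma)$, and for every $\Sigma\in\Hh$ this function of $A$ solves one and the same equation
$$
(\det A-1)\Box V+2(V+A\cdot\nabla V)=0 .
$$
One may hope that for general $f$ the left hand side is nonnegative. Integration over the hyperboloid $\det A=s^{2}$ would then give an ordinary differential inequality in $s$.

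Far out on the hyperboloid, $\gamma_{A}$ does not smooth in the direction $e_{\theta}$ and averages out the orthogonal direction. So the densities $\rho_{\theta}$ sit on the boundary circle of $\Hh$. The integral of $V$ over $\Hh$ barely diverges, and $\Phi(f)$ is the coefficient of the divergence. We isolate it by integrating $V^{\kappa}$ and letting $\kappa\to1$, in the same way as a Hardy norm is obtained from Bergman norms (compare \cite{Kulikov}).

The differential inequality is of second order, like the concavity of entropy power of Costa \cite{Costa} and Savar\'e--Toscani \cite{ST}. Also, unlike in \cite{IK}, the endpoint value $C(\infty)$ is not the desired bound. The norm of $f$ will appear in the coefficient of $1/s$ as $s\to\infty$.

\section{The proof of Theorems~\ref{main} and \ref{flow}}\label{proof}

Fix $\alpha\geq2$ and $f$ with $\|f\|_{2}=1$. For a positive definite $A$ put
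$$
Q_{A}=W_{f}*\gamma_{A},\qquad V(A)=V(Q_{A}).
$$
For a real symmetric matrix $B$ put
$$
\Lambda_{A}(B)=(\det A-1)\det B-\tr(AB)+1 .
$$
The first lemma is our local condition. It is the Robertson--Schr\"odinger uncertainty relation, written in the Bargmann--Fock space.

\begin{lemma}\label{local}
Let $\det A>1$. Then $Q_{A}$ is smooth and positive. The matrices
$$
B(y)=-\Hess\log Q_{A}(y),\qquad y\in\R^{2},
$$
lie in a closed convex set on which $\Lambda_{A}\geq 0$ and $\sqrt{\Lambda_{A}}$ is concave. If $\Lambda_{A}(B(y))=0$ for one $y$, then $f$ is a Gaussian.
\end{lemma}

\begin{proof}
For $M\in SL_{2}(\R)$ the quantity $\Lambda_{A}(B)$ does not change under $A\mapsto MAM^{T}$, $B\mapsto M^{-T}BM^{-1}$. So by (W2) we may assume $A=sI$ with $s>1$. Put
$$
z=\frac{x-ip}{2},\qquad \lambda=\frac{s-1}{2},\qquad \mu=1+\frac{1}{\lambda}.
$$
We have $g_{I,(x,p)}(v)=e^{ipv/2}g(v-x)$, so (W3) gives
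$$
Q_{I}=\frac{1}{4\pi}|F(z)|^{2}e^{-|z|^{2}},\qquad F(z)=e^{-z^{2}/2}\int_{\R}f(v)g(v)e^{zv}dv .
$$
Here $F\not\equiv0$ is entire and $|F(z)|\leq e^{|z|^{2}/2}$. Since $Q_{A}=Q_{I}*\gamma_{(s-1)I}$, we get
\begin{align}\label{QA}
Q_{A}=\mathrm{const}\cdot e^{-|z|^{2}/\lambda}\int_{\C}\big|F(\zeta)e^{\bar{z}\zeta/\lambda}\big|^{2}e^{-\mu|\zeta|^{2}}d\zeta,
\end{align}
where $d\zeta$ is the area measure. This function is smooth and positive.

Fix $z$. Let $G$ be the multiple of $F(\zeta)e^{\bar{z}\zeta/\lambda}$ which has norm one in the space of entire functions in $L^{2}(e^{-\mu|\zeta|^{2}}d\zeta)$. Since $\mu>1$, derivatives of $G$ and their products with polynomials lie in this space too. Let $\zeta_{0}=\langle\zeta G,G\rangle$, and let $X$ be multiplication by $\zeta-\zeta_{0}$. Integration by parts gives $X^{*}=\mu^{-1}\partial_{\zeta}-\bar{\zeta}_{0}$, and so $X^{*}X-XX^{*}=1/\mu$. With $b=\|XG\|^{2}$ and $c=\langle X^{2}G,G\rangle$, the Gram matrix of $XG$ and $X^{*}G$ is therefore
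$$
\Gamma=\begin{pmatrix}b&c\\ \bar{c}&b-1/\mu\end{pmatrix}\geq 0 .
$$

Let $\ell=\log Q_{A}$. Differentiating \eqref{QA} we find $\ell_{z\bar{z}}=-1/\lambda+b/\lambda^{2}$ and $\ell_{\bar{z}\bar{z}}=c/\lambda^{2}$. As $\partial_{\bar{z}}=\partial_{x}-i\partial_{p}$, this means
$$
b=\lambda-\lambda^{2}\tr B,\qquad c=-\lambda^{2}(B_{11}-B_{22}-2iB_{12}).
$$
So $\Gamma$ is an affine function of $B$, and $4\det B=(\tr B)^{2}-|c|^{2}/\lambda^{4}$. Using $s=1+2\lambda$ and $s^{2}-1=4\lambda(1+\lambda)$ we obtain
$$
\Lambda_{A}(B)=(1-\lambda\tr B)\big(1-(1+\lambda)\tr B\big)-\frac{1+\lambda}{\lambda^{3}}|c|^{2}=\frac{\mu}{\lambda^{2}}\det\Gamma .
$$
The required convex set is $\{B:\Gamma\geq0\}$, because $\sqrt{\det}$ is concave on positive semidefinite $2\times2$ matrices.

If $\det\Gamma=0$, then $X^{*}G$ is a multiple of $XG$. Hence $G'/G$ is affine, and $F$ is the exponential of a polynomial of degree at most two. The same is then true for the Fourier transform of $fg$, so $f\in L^{2}$ is a Gaussian.
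\end{proof}

In the coordinates \eqref{coord} define
$$
\mathcal{D}=(\det A-1)\Box+2(2\kappa-1)(\kappa+A\cdot\nabla).
$$
From now on $\E$ denotes the average over $y\in\R^{2}$ with respect to the probability density proportional to $Q_{A}^{\alpha}$.

\begin{lemma}\label{wave}
Let $f\in\mathcal{P}$ and $\det A>1$. Then
\begin{align}\label{ident}
\mathcal{D}(V^{\kappa})=2\kappa V^{\kappa}\Big[(\alpha-2)\,\E\Lambda_{A}(B)+(2\kappa+1-\alpha)\,\Lambda_{A}(\E B)\Big].
\end{align}
Consequently, if $\kappa\geq1$ and $2\leq\alpha\leq2\kappa+1$, then
\begin{align}\label{sub}
\mathcal{D}(V^{\kappa})\geq 2V^{\kappa}\delta(A),\qquad\text{where}\quad\delta(A):=\Big(\E\sqrt{\Lambda_{A}(B)}\Big)^{2}.
\end{align}
\end{lemma}

\begin{proof}
We first justify the computations. By (W1), $Q_{A}=P_{A}\gamma_{A+I}$, where $P_{A}$ is a polynomial of bounded degree depending smoothly on $A$. As $\alpha\geq2$, we can differentiate $J(A)=\int Q_{A}^{\alpha}$ twice under the integral sign.

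Moreover $\inf P_{A}>0$. Indeed, let $\omega=A/\sqrt{\det A}$. From $Q_{A}=Q_{\omega}*\gamma_{A-\omega}$ we see that $P_{A}(y)$ is the integral of a translate of $P_{\omega}\geq0$ against a fixed nondegenerate normal law. This integral is the $L^{1}$ norm of the translate. It is bounded below, because translation does not change the coefficients of top degree. It follows that all derivatives of $\ell=\log Q_{A}$ in $y$ grow at most polynomially, and we may integrate by parts against $Q_{A}^{\alpha}$.

Write $Q=Q_{A}$ and $A=\sum a_{j}\sigma_{j}$. For a symmetric matrix $N$ put $N_{j}=\frac{1}{2}\tr(\sigma_{j}N)$, so that
\begin{align}\label{lor}
N_{0}^{2}-N_{1}^{2}-N_{2}^{2}=\det N .
\end{align}
The heat equation reads $\partial_{j}Q=(\Hess Q)_{j}$. Hence $\Box Q=Q_{xxpp}-Q_{xpxp}=0$, and the fourth derivatives drop out of $\Box J$. By \eqref{lor} and $\Hess Q=Q(\nabla\ell\,\nabla\ell^{T}-B)$,
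$$
\Box J=\alpha(\alpha-1)\int Q^{\alpha-2}\det\Hess Q=\alpha(\alpha-1)J\,\E\big[\det B-\langle\cof B\,\nabla\ell,\nabla\ell\rangle\big].
$$
The rows of the cofactor matrix of a Hessian are divergence free. Therefore
$$
\mathrm{div}\big(Q^{\alpha}\cof B\,\nabla\ell\big)=Q^{\alpha}\big(\alpha\langle\cof B\,\nabla\ell,\nabla\ell\rangle-2\det B\big).
$$
The left hand side integrates to zero, so
\begin{align}\label{boxJ}
\Box J=(\alpha-1)(\alpha-2)J\,\E\det B .
\end{align}
Another integration by parts gives $\E B=\alpha\E\nabla\ell\,\nabla\ell^{T}$, and thus
\begin{align}\label{gradJ}
\partial_{j}J=\alpha J\,\big(\E[\nabla\ell\,\nabla\ell^{T}-B]\big)_{j}=-(\alpha-1)J\,(\E B)_{j}.
\end{align}
Now $V^{\kappa}$ is a constant multiple of $J^{2\kappa/(\alpha-1)}$. The chain rule together with \eqref{lor}, \eqref{boxJ} and \eqref{gradJ} yields
\begin{align*}
\Box(V^{\kappa})&=2\kappa V^{\kappa}\big[(\alpha-2)\E\det B+(2\kappa+1-\alpha)\det\E B\big],\\
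(\kappa+A\cdot\nabla)V^{\kappa}&=\kappa V^{\kappa}\big[1-\tr(A\,\E B)\big].
\end{align*}
Since $(\alpha-2)+(2\kappa+1-\alpha)=2\kappa-1$, these two formulas combine to \eqref{ident}.

By Lemma~\ref{local} we have $\Lambda_{A}(B)\geq0$, so $\E\Lambda_{A}(B)\geq\delta(A)$. By the concavity in the same lemma and Jensen's inequality, also $\Lambda_{A}(\E B)\geq\delta(A)$. As $\kappa(2\kappa-1)\geq1$, we get \eqref{sub}.
\end{proof}

\begin{remark}\label{range}
At $\kappa=1$ the two coefficients in \eqref{ident} are $\alpha-2$ and $3-\alpha$. Both are nonnegative exactly when $4\leq r\leq6$, and one of them vanishes in each case of Theorem~A.
\end{remark}

Next we describe $V(A)$ for large or degenerate $A$.

\begin{lemma}\label{infty}
Let $f\in\mathcal{P}$. There is a positive Lipschitz function $v$ on the set of symmetric matrices $0\leq K\leq I$ such that
$$
V(A)=\frac{v\big((A+I)^{-1}\big)}{\det(A+I)},\qquad v(0)=1,\qquad v(e_{\theta}e_{\theta}^{T})=V(\rho_{\theta}).
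$$
\end{lemma}

\begin{proof}
By (W1) we can write $W_{f}=R(\nabla)\gamma_{I}$, where $R$ is a real polynomial and $R(0)=\int W_{f}=1$. Then $Q_{A}=R(\nabla)\gamma_{A+I}$. For an arbitrary real $2\times2$ matrix $S$ put
$$
\psi_{S}=R(S\nabla)\gamma_{I},\qquad \tilde{v}(S)=V(\psi_{S}).
$$
Since $\int\psi_{S}=1$ and $\alpha\geq2$, the function $\tilde{v}$ is positive and of class $C^{2}$. For orthogonal $O$ we have $\psi_{SO}(y)=\psi_{S}(Oy)$, so $\tilde{v}(SO)=\tilde{v}(S)$. Hence $\tilde{v}(S)=v(SS^{T})$, where $v(K)=\tilde{v}(K^{1/2})$ is continuous for $K\geq0$ and $C^{1}$ for $K>0$.

If $SS^{T}=(A+I)^{-1}$, then $Q_{A}(y)=|\det S|\,\psi_{S}(S^{T}y)$, which gives the formula for $V(A)$. Also $\psi_{0}=\gamma_{I}$, so $v(0)=1$. If $S$ has columns $e_{\theta}$ and $0$, then $\psi_{S}(x,p)=\rho_{\theta}(x)\gamma(p)$, as one sees by taking Fourier transforms. So $v(e_{\theta}e_{\theta}^{T})=V(\rho_{\theta})$.

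It remains to bound the symmetric matrix $\nabla v(K)$ for $0<K\leq I$. Let $u_{1},u_{2}$ be orthonormal eigenvectors of $K$ with eigenvalues $s_{1}^{2},s_{2}^{2}$, and let $S$ have columns $s_{1}u_{1}$ and $s_{2}u_{2}$. The gradient of $\tilde{v}$ with respect to the $j$-th column of $S$ equals $2s_{j}\nabla v(K)u_{j}$. But $\tilde{v}$ is even in each column, so this gradient vanishes when that column is zero. Since $\tilde{v}\in C^{2}$, it is $O(s_{j})$ uniformly in $K$. Thus $\nabla v$ is bounded.
\end{proof}

In what follows $\nu=\kappa-1>0$, and
$$
d\mathrm{P}=\frac{\nu}{\pi}\,\frac{a^{\nu-1}}{(1+a)^{\nu+1}}\,da\,d\theta\qquad\text{on }(0,\infty)\times[0,\pi).
$$
This is a probability measure, and $\mathrm{P}(a\leq\varepsilon)=(\frac{\varepsilon}{1+\varepsilon})^{\nu}$.

\begin{lemma}\label{expansion}
Let $f\in\mathcal{P}$ and $\kappa>1$. Then $C$ is continuous and bounded on $[1,\infty)$. As $s\to\infty$,
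\begin{align}\label{asym}
C(s)=C(\infty)-\frac{2\nu\,(1-C(\infty))}{s}+o\left(\frac{1}{s}\right),\qquad C(\infty):=\int v\left(\frac{e_{\theta}e_{\theta}^{T}}{1+a}\right)^{\kappa}d\mathrm{P}.
\end{align}
\end{lemma}

\begin{proof}
Let $a=se^{-\tau}\in(0,s]$ be the smaller eigenvalue of $s\omega$. Then
$$
d\omega=\frac{s}{a^{2}}\left(1-\frac{a^{2}}{s^{2}}\right)da\,d\theta,
$$
and $K_{s}=(s\omega+I)^{-1}$ has eigenvalue $\frac{1}{1+a}$ on $e_{\theta}$ and $\frac{a}{a+s^{2}}$ on $e_{\theta}^{\perp}$. By Lemma~\ref{infty},
\begin{align}\label{Crep}
C(s)=\Big(1+\frac{1}{s}\Big)^{2\nu}\int k_{s}(a)\,v(K_{s})^{\kappa}d\mathrm{P},\qquad k_{s}(a)=\Big(1-\frac{a^{2}}{s^{2}}\Big)_{+}\Big(1+\frac{a}{s^{2}}\Big)^{-\kappa}.
\end{align}
This shows that $C$ is continuous and bounded. For $f=g$ we have $v\equiv1$, and also $C\equiv1$, because
\begin{align}\label{gauss}
\int_{\Hh}\frac{d\omega}{\det(s\omega+I)^{\kappa}}=2\pi\int_{0}^{\infty}\frac{\sinh\tau\,d\tau}{(s^{2}+1+2s\cosh\tau)^{\kappa}}=\frac{\pi}{\nu s(s+1)^{2\nu}} .
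\end{align}
Subtracting this case from \eqref{Crep} we get
$$
C(s)-1=\Big(1+\frac{1}{s}\Big)^{2\nu}\int k_{s}(a)\big(v(K_{s})^{\kappa}-1\big)d\mathrm{P}.
$$
Let $K_{\infty}=e_{\theta}e_{\theta}^{T}/(1+a)$, and let $L$ be a Lipschitz constant of $v^{\kappa}$. We have $|v(K_{\infty})^{\kappa}-1|\leq L/(1+a)$ for all $a$. For $a\leq s$ we also have
$$
|v(K_{s})^{\kappa}-v(K_{\infty})^{\kappa}|\leq\frac{La}{s^{2}},\qquad 0\leq1-k_{s}(a)\leq\frac{a^{2}+\kappa a}{s^{2}} .
$$
So the last integral differs from $C(\infty)-1$ by at most a constant times
$$
\int_{a\leq s}\frac{a}{s^{2}}\,d\mathrm{P}+\int_{a>s}\frac{1}{a}\,d\mathrm{P}=O\left(\frac{\log s}{s^{2}}\right).
$$
Expanding $(1+1/s)^{2\nu}$ gives \eqref{asym}.
\end{proof}

\begin{lemma}\label{monot}
Let $f\in\mathcal{P}$, $\kappa>1$ and $2\leq\alpha\leq2\kappa+1$. Then $C$ is nondecreasing on $[1,\infty)$, and
\begin{align}\label{deficit}
1-C(\infty)\geq\frac{1}{\pi}\int_{1}^{\infty}s(s-1)^{2\nu}\int_{\Hh}V(s\omega)^{\kappa}\delta(s\omega)\,d\omega\,ds .
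\end{align}
\end{lemma}

\begin{proof}
In the coordinates $A=s\omega$ we have
$$
\Box=\partial_{s}^{2}+\frac{2}{s}\partial_{s}-\frac{1}{s^{2}}\Delta_{\Hh},\qquad A\cdot\nabla=s\partial_{s}.
$$
Put $m(s)=(s-1)^{1+2\nu}(s+1)^{1-2\nu}$, so that $m'/m=(2s+4\nu)/(s^{2}-1)$. For a function $\varphi$ of $s$ alone, direct differentiation gives
\begin{align}\label{radial}
\mathcal{D}\left(\frac{\varphi(s)}{s(s+1)^{2\nu}}\right)=\frac{(s^{2}-1)\varphi''+(2s+4\nu)\varphi'}{s(s+1)^{2\nu}}=\frac{(m\varphi')'}{s(s-1)^{2\nu}} .
\end{align}

Fix a smooth nonincreasing $\chi$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and let $\chi_{n}(\omega)=\chi(\tau-n)$, $n\geq1$. The functions $\Delta_{\Hh}\chi_{n}$ are uniformly bounded and vanish for $\tau\leq n$. By Green's formula on $\Hh$,
$$
\int_{\Hh}\chi_{n}\mathcal{D}(V^{\kappa})d\omega=\mathcal{D}\left(\int_{\Hh}\chi_{n}V^{\kappa}d\omega\right)-\frac{s^{2}-1}{s^{2}}\int_{\Hh}V^{\kappa}\Delta_{\Hh}\chi_{n}\,d\omega .
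$$
By Lemma~\ref{infty} we have $V(s\omega)\leq\mathrm{const}\cdot e^{-\tau}$ for all $s\geq1$, and $e^{-\kappa\tau}$ is integrable on $\Hh$. So as $n\to\infty$ the two integrals on the right converge, uniformly in $s$, to $\int_{\Hh}V^{\kappa}d\omega$ and to $0$. Using \eqref{sub}, \eqref{radial} and monotone convergence we conclude that
\begin{align}\label{ode}
(mC')'\geq\frac{2\nu}{\pi}\,s(s-1)^{2\nu}\int_{\Hh}V(s\omega)^{\kappa}\delta(s\omega)\,d\omega\geq0
\end{align}
in the sense of distributions on $(1,\infty)$. In particular $C$ is locally Lipschitz there, and $mC'$ is a nondecreasing function.

Suppose $mC'=-\varepsilon<0$ at some $s_{0}>1$. Then $C'\leq-\varepsilon/m$ on $(1,s_{0})$. Since $1/m$ is not integrable at $1$, this contradicts the boundedness of $C$. Hence $mC'\geq0$, and $C$ is nondecreasing.

Let $m_{\infty}=\lim_{s\to\infty}m(s)C'(s)\in[0,\infty]$. Since $m(s)/s^{2}\to1$,
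$$
s\big(C(\infty)-C(s)\big)=s\int_{s}^{\infty}C'\longrightarrow m_{\infty}.
$$
Comparing with \eqref{asym} we find $m_{\infty}=2\nu(1-C(\infty))$. On the other hand $mC'\geq0$, so $m_{\infty}$ is at least the integral over $(1,\infty)$ of the middle term in \eqref{ode}. This is \eqref{deficit}.
\end{proof}

\begin{proof}[Proof of the inequality \eqref{strich}]
Let $2\leq\alpha\leq3$, $f\in\mathcal{P}$ and $\|f\|_{2}=1$. Lemma~\ref{monot} applies for every $\kappa>1$. As $\nu\to0$, the measure $\mathrm{P}$ concentrates at $a=0$, and $v^{\kappa}\to v$ uniformly. By Lemma~\ref{infty} and \eqref{Phi},
$$
C(\infty)\longrightarrow\frac{1}{\pi}\int_{0}^{\pi}V(\rho_{\theta})d\theta=\Phi(f).
$$
Applying Fatou's lemma to \eqref{deficit} we obtain
\begin{align}\label{deficit1}
1-\Phi(f)\geq\frac{1}{\pi}\int_{1}^{\infty}\int_{\Hh}V(s\omega)\,\delta(s\omega)\,s\,d\omega\,ds\geq0 .
\end{align}
Thus \eqref{strich} holds on $\mathcal{P}$, and by density on $L^{2}(\R)$.
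\end{proof}

\section{General $f$ and the cases of equality}\label{equal}

Let $f\in L^{2}(\R)$ with $\|f\|_{2}=1$, and choose $f_{n}\in\mathcal{P}$ of norm one converging to $f$. Fix $A$ with $\det A\geq1$. By (W1) the functions $W_{f_{n}}*\gamma_{A}$ converge to $W_{f}*\gamma_{A}$ uniformly, together with all derivatives. They are probability densities, so by Scheff\'e's lemma they converge in $L^{1}$, and hence in $L^{\alpha}$. Marking the dependence on the function by a subscript, we get $V_{f_{n}}(A)\to V_{f}(A)$. If $\det A>1$, then also $B_{f_{n}}(y)\to B_{f}(y)$ for every $y$, and Fatou's lemma gives
$$
\delta_{f}(A)\leq\liminf_{n\to\infty}\delta_{f_{n}}(A).
$$
So the right hand sides of \eqref{deficit} and \eqref{deficit1} are lower semicontinuous along this sequence, and the same is true for $C(s)$ at each fixed $s$.

Under the assumptions of Theorem~\ref{flow}, Lemma~\ref{monot} now shows that for every $s_{0}\geq1$
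$$
C_{f}(s_{0})+\frac{1}{\pi}\int_{1}^{\infty}s(s-1)^{2\nu}\int_{\Hh}V_{f}(s\omega)^{\kappa}\delta_{f}(s\omega)\,d\omega\,ds\leq1 .
$$
In particular $C_{f}(s_{0})\leq1$. Under the assumptions of Theorem~\ref{main} we have $\Phi(f_{n})\to\Phi(f)$ by \eqref{strich}, so \eqref{deficit1} holds for $f$.

If $C_{f}(s_{0})=1$ or $\Phi(f)=1$, then $\delta_{f}(A)=0$ for some $A$ with $\det A>1$. Hence $\Lambda_{A}(B(y))=0$ for some $y$, and $f$ is a Gaussian by Lemma~\ref{local}.

Conversely, let $f$ be a Gaussian of norm one, so that $W_{f}$ is a translate of $\gamma_{\Sigma}$ with $\Sigma\in\Hh$. Then $V(A)=1/\det(A+\Sigma)$. By \eqref{gauss} and the invariance of $d\omega$ we get $C\equiv1$. Finally, by \eqref{Phi},
$$
\Phi(f)=\frac{1}{\pi}\int_{0}^{\pi}\frac{d\theta}{\langle\Sigma e_{\theta},e_{\theta}\rangle}=\frac{1}{\sqrt{\det\Sigma}}=1 .
$$
This completes the proofs of Theorems~\ref{main} and \ref{flow}. \qed

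\end{document}
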